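\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\db}{\bar\partial}
\newcommand{\sq}{\mathsf q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Geroch conjecture for complete toric manifolds]{On the Geroch conjecture for complete toric Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

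\begin{document}
\begin{abstract}
Andersson, Dahl and Nilsson showed that simply connected toric gravitational instantons with finitely many fixed points are
Belinski--Zakharov solitons. We prove a solitonic form of Geroch's conjecture with no hypothesis on the curvature, the ends or the
topology. The universal cover of a complete toric Ricci-flat $4$-manifold with a fixed point is a soliton with finitely or infinitely
many poles, given by a closed formula in two meromorphic inner functions. Conversely, such pairs of functions define complete metrics
with at worst conical singularities. The proof combines a Schwarz lemma for Ricci-flat metrics with an inverse spectral theorem, which
identifies the harmonic maps obeying the Schwarz lemma with arbitrary pairs of Schur functions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
In the presence of two commuting Killing fields the vacuum Einstein equations become integrable, and an infinite-dimensional group acts
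on their local solutions. Geroch, who found this group, conjectured that it produces every solution with vanishing twist constants from
flat space \cite{Geroch}. Hauser and Ernst confirmed this near a regular point of an axis \cite{HE}. The transformations with finitely
many poles in the spectral parameter give the solitons of Belinski and Zakharov \cite{BZ}. In Riemannian signature a global version of
the conjecture was recently proved by Andersson, Dahl and Nilsson \cite{ADN}: a simply connected toric Ricci-flat manifold that is
complete, has quadratic curvature decay, and has a finite non-zero number of fixed points is a soliton, and its metric is a ratio of Hankel
determinants. Their proof compares the metric with a soliton through a uniqueness theorem. It therefore needs the asymptotic form of the
metric, which is supplied by work of Li and Sun \cite{LS26}, and a finite number of fixed points.

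Several important examples lie outside this class: the hyperk\"ahler manifolds of infinite topological type of Anderson, Kronheimer and
LeBrun \cite{AKL}, the periodic metrics with Kasner ends of Khuri, Reiris, Weinstein and Yamada \cite{KRWY}, and the periodic metrics
that Ozuch obtains as blow-up limits of closed Einstein manifolds \cite{Oz}. We show that completeness alone forces the soliton
structure, and we determine the data that parametrise it.

We first fix the terminology. An oriented Ricci-flat $4$-manifold is \emph{toric} if the torus $T^2$ acts on it effectively and
isometrically, with connected stabilisers \cite{LS25}. Let $\Hb$ be the open upper half-plane. A \emph{Schur function} is a holomorphic
function $\alpha$ on $\Hb$ with $|\alpha|\le1$. It is \emph{meromorphic inner} if it extends meromorphically to $\C$ with $|\alpha|=1$ on $\R$.
The rational meromorphic inner functions are the finite Blaschke products, constants included. We call a metric a \emph{soliton, with
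finitely or infinitely many poles}, if it has global Weyl coordinates in which its Gram matrix is a locally uniform limit of Gram
matrices of Belinski--Zakharov solitons on $\R^4$.

\begin{mainthm}[Complete toric Ricci-flat manifolds are solitons]\label{thm:main}
Let $(M,g)$ be a complete toric Ricci-flat manifold whose torus action has a fixed point. Then its universal cover is a soliton, with
finitely or infinitely many poles. It is given by a closed formula in two meromorphic inner functions $\alpha_+,\alpha_-$, and its fixed
points correspond to the real solutions of
\begin{equation}\label{eq:nodes}
\frac{x-i}{x+i}\,\alpha_+(x)\,\alpha_-(x)=1 .
\end{equation}
Conversely, every pair of meromorphic inner functions for which \eqref{eq:nodes} has a real solution defines a complete toric
Ricci-flat metric, smooth up to conical singularities along the axis.
\end{mainthm}
The closed formula is \eqref{eq:closed}, and the detailed statement is Theorem~\ref{thm:full}. The pair $(\alpha_+,\alpha_-)$ is unique once
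coordinates are fixed. It is rational exactly when there are finitely many fixed points, and then we recover the solitons of
\cite{ADN}. In particular their soliton data are unique up to scaling, which is left open in \cite[Rem.~9.12]{ADN}.

Theorem~\ref{thm:main} is a special case of a statement about harmonic maps. In Weyl coordinates $k=z+i\rho$ a toric Ricci-flat metric is
described by a solution $\tau\colon\Hb\to\Hb$ of the Ernst equation. We call $\tau$ \emph{contractive} if both $|\partial\tau/\partial k|$ and
$|\partial\tau/\partial\bar k|$ are at most $\im\tau/(2\rho)$.

\begin{mainthm}[Inverse spectral theorem]\label{thm:spec}
There is a homeomorphism, for locally uniform convergence, from the space of contractive solutions with $\tau(i)=i$ onto the space of all
pairs $(\alpha_+,\alpha_-)$ of Schur functions. Its inverse is given by \eqref{eq:closed}. The solitons on $\R^4$ form a dense subset.
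\end{mainthm}

There are two things that we do not prove. As in \cite{ADN}, the absence of conical singularities is a lattice condition on the rod
vectors, and we do not decide which data satisfy it. In particular the toric case of the Bando--Kasue--Nakajima conjecture, proved in
\cite{ADN2} for groups at infinity in $SU(2)$, is not settled here. Also, we establish the conjecture of Geroch in its solitonic form, and
do not construct a group acting transitively on complete metrics.

The closest earlier work is \cite{ADN}, whose Hankel formula is the finite-dimensional case of \eqref{eq:closed}, and \cite{LS26}. Under
quadratic curvature decay, Li and Sun prove that the orbit space has non-positive curvature and deduce the existence of Weyl
coordinates. Our Lemma~\ref{lem:identity} splits their differential inequality into two exact identities, one for each orientation. The
idea of encoding a solution by holomorphic data goes back to \cite{HE} and to the twistor description of Woodhouse and Mason \cite{WM}.
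Our normalisation at a base point resembles that of \cite{DPW}, and the integration along the axis in \S\ref{sec:axis} follows the method
of \cite{LT}. Flows on pairs of Weyl functions are familiar from the Toda lattice \cite{Remling}. What is new is that completeness puts the
data into the Schur class, and that every element of this class occurs. One consequence of Theorem~\ref{thm:full} is that, for finitely
many fixed points, curvature decay need not be assumed. This is close to the subject of \cite{CD,Oz2}, and we claim no priority for it.

The proof has three parts. First, a maximum principle on $M$ shows that $\tau$ is contractive, and this gives global Weyl coordinates
(\S\ref{sec:schwarz}). Second, we integrate the Lax pair along the hyperbolic geodesic from the branch point of the spectral curve to a
base point. Contractivity is exactly what makes the unit disc invariant under the resulting Riccati equation, and we obtain two Schur
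functions that determine $\tau$ (\S\ref{sec:data}). Third, the solitons of \cite{ADN} realise a dense set of pairs, and compactness gives
the rest (\S\ref{sec:formula}). The behaviour on the axis is treated in \S\ref{sec:axis}, and the parts are assembled in \S\ref{sec:proofs}.
Notation is set up in \S\ref{sec:toric}, and \S\ref{sec:examples} contains examples.

\section{Toric Ricci-flat metrics}\label{sec:toric}
This section writes the field equations as a first-order system and recalls the local form of the metric near the axis.

\subsection{The field equations}
Let $(M,g)$ be toric Ricci-flat with a fixed point. We use the following facts from \cite[\S2.1]{LS25} and \cite[\S2.1]{ADN}. The orbit
space $\cB$ is a connected surface with boundary and corners. Over its interior $\cB^\circ$ the horizontal distribution is integrable, and
$g=G_{ab}\,d\theta^ad\theta^b+\hat g$. Put $\rho=\sqrt{\det G}$, $u=\log\rho$ and $S=\frac12G^{-1}dG$, and let $K$ be the Gaussian curvature of $\hat g$. Then
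\begin{equation}\label{eq:base}
\Delta\rho=0,\qquad \operatorname{Hess}u+\tr(S\otimes S)=K\hat g .
\end{equation}
We write
\begin{equation}\label{eq:G}
G=\frac\rho y\,|d\theta^1+\tau\,d\theta^2|^2,\qquad y=\im\tau>0 .
\end{equation}
The trace of \eqref{eq:base} is $4K=y^{-2}|d\tau|^2-|du|^2$. Where $d\rho\ne0$, a harmonic conjugate $z$ gives the Weyl coordinate $k=z+i\rho$, and
$\hat g=e^{2\nu}|dk|^2$. With $\partial=\partial/\partial k$, the remaining equations are the Ernst equation
\begin{equation}\label{eq:ernst}
4\,\partial\db\tau+\frac i\rho(\partial\tau-\db\tau)+\frac{4i}y\,\partial\tau\,\db\tau=0
\end{equation}
and the quadrature for $\nu$. Put
\[
a_+=\frac{2\rho\,\partial\tau}y,\qquad a_-=-\frac{2\rho\,\partial\bar\tau}y,\qquad n_\pm=|a_\pm|^2,\qquad q=a_+a_-,\qquad Q=\frac{d\re\tau}y .
\]
On quantities carrying the subscript $\pm$, let $D$ and $\bar D$ be the $(1,0)$- and $(0,1)$-components of the connection $d\pm iQ$. For the
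subscript $+$ this means
\begin{equation}\label{eq:conn}
4i\rho D=4i\rho\,\partial+a_--a_+,\qquad 4i\rho\bar D=4i\rho\,\db+\bar a_--\bar a_+,\qquad D\bar D-\bar DD=-\frac{n_+-n_-}{8\rho^2}.
\end{equation}
Substitution shows that \eqref{eq:ernst} is equivalent to either of the two equations
\begin{equation}\label{eq:dirac}
4i\rho\,\bar Da_\pm=\bar a_\mp-a_\pm .
\end{equation}
The quadrature and the formula for $K$ become
\begin{equation}\label{eq:nu}
8\rho\,\partial\nu=i(1-q),\qquad 32\rho^2\,\partial\db\nu=2-n_+-n_- .
\end{equation}
The reflection $\tau\mapsto-\bar\tau$ exchanges the subscripts $+$ and $-$. A change of basis in $SL(2,\R)$ acts on $\tau$ by a M\"obius
transformation, and on $(a_\pm,Q)$ by a gauge transformation $a_\pm\mapsto e^{\pm i\vartheta}a_\pm$.

A smooth solution $\tau\colon\Hb\to\Hb$ of \eqref{eq:ernst} is contractive if and only if $|a_\pm|\le1$. We call it \emph{normalised} if $\tau(i)=i$.
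Contractive solutions are $1$-Lipschitz for the hyperbolic metrics. By elliptic regularity they are real-analytic, and the normalised ones
form a compact set in $C^\infty_{\rm loc}$.

\subsection{The axis}
\begin{definition}\label{def:regular}
A solution on $\Hb$ is \emph{regular} if there is a closed discrete set $W\subset\R$ of \emph{turning points} such that near each point of
$\R\setminus W$, resp.\ near each $w\in W$, in a basis of determinant $\pm1$,
\begin{equation}\label{eq:forms}
G=\begin{pmatrix}\rho^2A&\rho^2B\\ \rho^2B&C\end{pmatrix},\qquad\text{resp.}\qquad G=\begin{pmatrix}tA&stB\\ stB&sC\end{pmatrix}.
\end{equation}
Here $A,B,C$ are smooth in $(\rho^2,z)$, resp.\ in $(s,t)$, where $s,t\ge0$, $\rho^2=4st$ and $z-w=t-s$.
\end{definition}
The components of $\R\setminus W$ are the \emph{rods}. On a rod, $G$ has a constant one-dimensional kernel. The \emph{normalised rod vector} is the
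vector in this kernel whose cone angle is $2\pi$. We use three local results of \cite{ADN}.
\begin{enumerate}[leftmargin=*,label=\textup{(A\arabic*)}]
\item\label{A1} For a smooth toric Ricci-flat metric, $k$ extends to a local homeomorphism from a neighbourhood of each point of $\partial\cB$ to
$\overline\Hb=\Hb\cup\R$. The matrix $G$ has the forms \eqref{eq:forms}, and the turning points correspond to the fixed points \cite[Lemma~3.3]{ADN}.
\item\label{A2} If $G$ is real-analytic in $(\rho^2,z)$, with a constant null vector on the axis, then it has the first form. If $G$ is real-analytic in
$(s,t)$, with linearly independent constant null vectors on $\{t=0\}$ and on $\{s=0\}$, then it has the second \cite[Lemma~7.4]{ADN}.
\item\label{A3} A regular solution extends to a smooth metric if and only if all pairs of consecutive normalised rod vectors are bases of one
lattice \cite[Rem.~2.7]{ADN}. We call this the \emph{lattice condition}.
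\end{enumerate}
As in \cite{ADN,LS25}, a regular solution that may violate the lattice condition is called a metric with conical singularities.

\section{A Schwarz lemma}\label{sec:schwarz}
This section shows that the Ernst potential of a complete metric is contractive and is defined on the whole half-plane.

Put $\cN_\pm=(n_\pm-1)|du|^2$. Up to a constant factor, $n_\pm|du|^2$ is the squared norm of the $(1,0)$- or $(0,1)$-part of $d\tau/y$. So $\cN_\pm$ are
smooth on all of $\cB^\circ$, including the critical points of $\rho$, which are isolated. They are components of the curvature of $g$. Indeed,
$\cN_++\cN_-=8K$, and $K$ is the sectional curvature of the horizontal planes. The difference $\cN_+-\cN_-$ is a multiple of the Jacobian of $\tau$,
hence of the commutator of the two shape operators of the orbit. Since the orbits have flat normal bundle, the Ricci equation expresses
this commutator by the curvature tensor. Thus
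\begin{equation}\label{eq:Nbound}
|\cN_\pm|\le C\,|\mathrm{Rm}_g| .
\end{equation}

\begin{lemma}\label{lem:identity}
Where $\cN_+>0$, the function $\psi=\log\cN_+$ satisfies
\begin{equation}\label{eq:identity}
\Delta\psi+\frac{|d\psi|^2+3\langle du,d\psi\rangle}{n_+}=\frac34\Bigl(1+\frac3{n_+}\Bigr)\cN_+ .
\end{equation}
Here $1/n_+=|du|^2/(\cN_++|du|^2)$ is smooth. The same holds for $\cN_-$.
\end{lemma}
\begin{proof}
By continuity we may assume $du\ne0$. Write $n=n_+$, $n'=n_-$ and $V=\rho Da_+-\frac i4a_+$. By \eqref{eq:dirac},
\[
\rho\,\partial n=\bar a_+V+\tfrac i4q,\qquad \rho^2D\bar Da_+=\tfrac i4\rho Da_+-\tfrac1{16}(a_+-\bar a_-).
\]
Using the commutator in \eqref{eq:conn}, and then eliminating $V$, we find
\begin{align*}
\rho^2\partial\db n&=|V|^2+\frac{n'-2n}{16}+\frac{n(n-n')}8\\
&=\frac{|\rho\,\partial n|^2}n+\frac{\re(i\bar q\rho\,\partial n)}{2n}+\frac{(n-1)(n-n')}8 .
\end{align*}
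Now $\psi=\log(n-1)-2\nu-2u$. Put $Y=\rho\,\partial n/(n-1)$. By \eqref{eq:nu}, $X=\rho\,\partial\psi$ equals $Y+\frac i4(3+q)$, and
\[
\rho^2\partial\db\psi=-\frac{|Y|^2}n+\frac{\re(i\bar qY)}{2n}+\frac{3n-n'+6}{16}.
\]
Insert $Y=X-\frac i4(3+q)$ and $|q|^2=nn'$. All terms in $q$ and $n'$ cancel, leaving
\[
\rho^2\partial\db\psi=-\frac{|X|^2}n-\frac{3\re(iX)}{2n}+\frac{3(n-1)(n+3)}{16n}.
\]
Multiplying by $4|du|^2=4e^{-2\nu}\rho^{-2}$, and using $\rho\,\partial u=-i/2$, gives \eqref{eq:identity}.
\end{proof}

\begin{proposition}[Schwarz lemma]\label{prop:schwarz}
If $(M,g)$ is complete, then $\cN_\pm\le0$.
\end{proposition}
\begin{proof}
We use a cut-off argument of the type of \cite{CY}. Suppose that $\cN=\max(\cN_+,\cN_-)$ is positive somewhere, and fix a large $L$.

\emph{Choice of a point.} Start at a point where $\cN>0$. If some point within distance $L\cN^{-1/2}$ has a value of $\cN$ more than four times as large,
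move there, and repeat. The steps decrease geometrically, and $\cN$ is bounded on bounded sets by \eqref{eq:Nbound}, so the process stops.
After rescaling $g$ and perhaps exchanging the subscripts, we have $o\in\cB^\circ$ with $\cN_+(o)=1$ and $\cN\le4$ on the ball of radius $L$ about $o$.
On this ball $K\le1$.

Let $r$ be the distance from $o$, and put $b=1-r^2/L^2$ and $\chi=-2\log b$. For small $\varepsilon>0$ consider $\psi-\chi+\varepsilon u$ on
$\{\cN_+>0,\ r<L\}\cap\cB^\circ$. It tends to $-\infty$ at the boundary of this set, since $u\to-\infty$ at $\partial\cB$. So it has a maximum at an interior
point $x$. Comparison with $o$ gives $\cN_+b^2\ge\frac12$ at $x$ if $\varepsilon$ is small. A minimising geodesic from $o$ to $x$ stays in $\cB^\circ$,
because the stabiliser of an interior point of its horizontal lift fixes the whole lift. By Calabi's device of moving $o$ slightly along this
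geodesic, we may treat $r$ as smooth at $x$ if $x\ne o$.

\emph{The inequality at $x$.} There $d\psi=d\chi-\varepsilon\,du$ and $\Delta\psi\le\Delta\chi+\varepsilon|du|^2$, as $\Delta u=-|du|^2$. With $n=n_+>1$,
Lemma~\ref{lem:identity} gives
\begin{equation}\label{eq:atmax}
\frac34\cN_+\le\Delta\chi+\frac3n\langle du,d\chi\rangle+2|d\chi|^2+\varepsilon\Bigl(1-\frac{3-2\varepsilon}n\Bigr)|du|^2 .
\end{equation}
If $n<2$, the last term is negative. If $n\ge2$, then $|du|^2=\cN_+/(n-1)\le4$, so it is at most $4\varepsilon$.

Let $u'=\langle du,dr\rangle$. Then $\Delta r+u'$ is the Laplacian on $M$ of the distance from an orbit, so it is at most $3/r$. Along the geodesic,
\eqref{eq:base} gives $u''\le K-\frac12u'^2\le1-\frac12u'^2$, whence $u'\le2/r+\sqrt2$. Use this bound if $n<2$, and $|u'|\le2$ if $n\ge2$. In both cases
\[
\Delta r+\frac3nu'\le\frac3r+\Bigl(\frac3n-1\Bigr)u'\le\frac7r+3 .
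\]
Since $\chi'=4r/(L^2b)$ and $\chi''\le12/(Lb)^2$, the inequality \eqref{eq:atmax} gives $\cN_+b^2\le C(L^{-1}+\varepsilon)$ with a universal constant $C$. This
also holds if $x=o$. For large $L$ and small $\varepsilon$ it contradicts $\cN_+b^2\ge\frac12$.
\end{proof}

\begin{proposition}[global Weyl coordinates]\label{prop:weyl}
Let $(M,g)$ be complete, and let $\tilde\cB$ be the universal cover of $\cB$. Then $k$ is a homeomorphism of $\tilde\cB$ onto $\overline\Hb$ and a
conformal diffeomorphism on the interior. The function $\tau$ is a regular contractive solution. The group $\pi_1(M)$ is trivial or infinite
cyclic, and it acts by translations in $z$.
\end{proposition}
\begin{proof}
Off the critical points of $\rho$ we have $|a_\pm|\le1$. So \eqref{eq:nu} gives $|d\nu|\le\frac12|du|$, where $e^{-\nu}=|d\rho|$. Hence $\log|d\rho|$ stays bounded
near an isolated critical point, and there are no critical points.

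The hyperbolic metric of $\Hb$ pulls back under $k$ to $|du|^2\hat g$. For this metric $u$ and $\log|du|=-\nu-u$ are Lipschitz. So a path of finite
length for it has finite $\hat g$-length and converges in $\tilde\cB^\circ$. Thus $k\colon\tilde\cB^\circ\to\Hb$ is a local isometry from a complete surface,
hence a diffeomorphism.

By \ref{A1}, $k$ extends to a local homeomorphism $\tilde\cB\to\overline\Hb$, which is injective because it is injective on the interior. On a vertical
segment $e^\nu\le C\rho^{-1/2}$ as $\rho\to0$. So the segment has finite length and converges in $\tilde\cB$, and the extension is onto. Regularity is
\ref{A1}. Finally $\pi_1(M)=\pi_1(\cB)$ by \cite[Rem.~3.9]{ADN}. Deck transformations are conformal and preserve $\rho$ and the orientation, so they form a
discrete group of translations.
\end{proof}

\section{The spectral data}\label{sec:data}
This section attaches two Schur functions to a contractive solution, and shows that they determine it.

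For $k\in\Hb$ and a spectral parameter $\kappa$ put
\[
\lambda=\lambda_k(\kappa)=\frac{\kappa-k}{\kappa-\bar k},\qquad \eta=\lambda^{-1/2}.
\]
With $G^{-1}dG=J_k\,dk+J_{\bar k}\,d\bar k$, the linear system
\begin{equation}\label{eq:lax}
d\Psi+\tfrac12\bigl((1-\eta)J_k\,dk+(1-\eta^{-1})J_{\bar k}\,d\bar k\bigr)\Psi=0,\qquad\Psi\in\C^2,
\end{equation}
is integrable for every $\kappa$; this is the standard Lax pair of the Ernst equation \cite{BZ,BM}. The ratio
$\zeta=-(\Psi^1+\tau\Psi^2)/(\Psi^1+\bar\tau\Psi^2)$, treated as a quantity with subscript $+$, satisfies
\begin{equation}\label{eq:zeta}
4i\rho D\zeta=\eta\,(a_+-a_-\zeta^2),\qquad 4i\rho\bar D\zeta=-\eta^{-1}(\bar a_--\bar a_+\zeta^2).
\end{equation}
In terms of $\alpha_+=-\eta\zeta$ the square root disappears, and we obtain the upper sign of
\begin{equation}\label{eq:riccati}
\begin{aligned}
4i\rho D\alpha_\pm&=\lambda^{-1}(\alpha_\pm-a_\pm)-\alpha_\pm+a_\mp\alpha_\pm^2,\\
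4i\rho\bar D\alpha_\pm&=\bar a_\mp-\alpha_\pm+\lambda\alpha_\pm(1-\bar a_\pm\alpha_\pm).
\end{aligned}
\end{equation}
The lower sign is the same system for $-\bar\tau$.

\begin{proposition}\label{prop:data}
Let $\tau$ be contractive. For each $\kappa\in\Hb$ the system \eqref{eq:riccati} has a unique solution $\alpha_\pm(\kappa,k)$ that is bounded near $k=\kappa$. It
is real-analytic on $\Hb\times\Hb$ and holomorphic in $\kappa$, and
\[
\alpha_\pm(k,k)=a_\pm(k),\qquad|\alpha_\pm|\le1 .
\]
\end{proposition}
\begin{proof}
We treat the upper sign and write $\alpha=\alpha_+$.

\emph{Construction.} The function $\eta$ is defined on the double cover of $\Hb$ branched at $\kappa$, which is a disc. In the coordinate $v$ with
$v^2=k-\kappa$ we have $\eta=(\bar k-\kappa)^{1/2}/v$. So $\eta\,dk$ and $\eta^{-1}d\bar k$ are real-analytic across $v=0$, and \eqref{eq:zeta} has a unique
solution with values in $\C P^1$ and $\zeta=0$ at $v=0$. The deck transformation, combined with $\zeta\mapsto-\zeta$, preserves \eqref{eq:zeta}. Hence
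$\zeta$ is odd in $v$, and $\alpha=-\eta\zeta$ is a function of $k$. Any solution $\alpha$ that is bounded near $\kappa$ has $\zeta=0$ at $v=0$, which gives
uniqueness.

\emph{Holomorphy.} Near a point $k=\kappa=\kappa_0$ replace $\bar k$ by an independent variable $k'$. Then \eqref{eq:zeta} is an integrable holomorphic
system in $(v,k')$, depending holomorphically on $\kappa$. On $\{v=0\}$ its second equation is linear and homogeneous. So the solution that vanishes at
$(v,k')=(0,\bar\kappa_0)$ vanishes on all of $\{v=0\}$, and it is our $\zeta$. It is holomorphic in $(v,k',\kappa)$ and odd in $v$, so $\alpha$ is holomorphic in
$(k,k',\kappa)$. Transport along a path that avoids $\kappa$ preserves the holomorphic dependence on $\kappa$. Letting $k\to\kappa$ in the first equation of
\eqref{eq:riccati} gives $\alpha(k,k)=a_+(k)$.

\emph{The bound.} Let $k$ run along a hyperbolic geodesic issuing from $\kappa$, with arclength $\ell$. Its velocity is $-i\rho\lambda/|\lambda|$. With
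$m=\re(\bar a_+\alpha)$, \eqref{eq:riccati} gives
\[
2\frac{d|\alpha|^2}{d\ell}=-\frac{|\alpha|^2-m}{|\lambda|}+|\lambda||\alpha|^2(1-m)+(1-|\alpha|^2)\re\Bigl(\frac\lambda{|\lambda|}a_-\alpha\Bigr).
\]
Suppose that $1\le|\alpha|\le1/|\lambda|$. Then the sum of the first two terms is non-decreasing in $m$, and $m\le|\alpha|$ because $|a_+|\le1$. So this sum is at most
\[
-|\alpha|(|\alpha|-1)\bigl(|\lambda|^{-1}+|\lambda||\alpha|\bigr)\le0 .
\]
Hence $2\,d|\alpha|^2/d\ell\le|\alpha|(|\alpha|^2-1)$ in this range. Since $|\lambda|<1$, and $|\alpha|\le1$ at $\ell=0$, Gronwall's inequality shows that $|\alpha|$
never exceeds $1$.
\end{proof}

We call the Schur functions $\alpha_\pm=\alpha_\pm(\cdot,i)$ the \emph{spectral data} of $\tau$. An isometry of the target multiplies them by reciprocal
unimodular constants, and rotations about $\tau(i)$ realise all such constants.

\begin{lemma}\label{lem:inj}
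On normalised contractive solutions the map $\tau\mapsto(\alpha_+,\alpha_-)$ is injective and continuous.
\end{lemma}
\begin{proof}
Let $c_j^\pm(k)=\partial_\kappa^j\alpha_\pm(\kappa,k)|_{\kappa=k}$, so that $c_0^\pm=a_\pm$. Differentiate \eqref{eq:riccati} $j$ times in $\kappa$ and put $\kappa=k$. This gives
\[
\partial c_j^\pm=\Bigl(1+\frac1{2j+2}\Bigr)c_{j+1}^\pm+P_j^\pm,\qquad \db c_j^\pm=\tilde P_j^\pm,
\]
where $P_j^\pm,\tilde P_j^\pm$ are universal polynomials in $1/\rho$, in $\bar a_\pm$ and in the $c_l^\pm$ with $l\le j$. By induction, all derivatives of $\tau$ at $i$
are determined by the numbers $c_j^\pm(i)$. As $\tau$ is real-analytic, the map is injective. Conversely, the first equation expresses each $c_j^\pm(i)$
by finitely many derivatives of $\tau$ at $i$. Schur functions form a normal family, so the map is continuous.
\end{proof}

\section{The closed formula}\label{sec:formula}
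This section computes the spectral data of the solitons on $\R^4$ and proves Theorem~\ref{thm:spec}.

\subsection{Solitons}\label{subsec:solitons}
Let $\omega$ be a positive measure on $\R$ with $n$ atoms, and let $0\le r<n$. Write $\cP_r$ for the polynomials of degree at most $r$, and $f^*$ for
the polynomial whose coefficients are conjugate to those of $f$. For non-real $k$ put
\[
\varpi_k(x)=\frac{x-k}{|x-k|},\qquad d\omega_k=\frac{d\omega}{|x-k|}.
\]
Since $\im\varpi_k$ has a fixed sign, the bilinear form $\int\varpi_kfg\,d\omega$ is non-degenerate on $\cP_{r-1}$. So there is a unique monic $p=p_k$ of
degree $r$ with
\begin{equation}\label{eq:orth}
\int\varpi_k\,p\,g\,d\omega=0\qquad(g\in\cP_{r-1}).
\end{equation}
Define
\[
\tau_\omega(k)=-\int\varpi_k\,p^2\,d\omega,\qquad N=\int|p|^2\,d\omega_k .
\]
By \eqref{eq:orth}, one factor $p$ in $\tau_\omega$ may be replaced by any monic polynomial of degree $r$. Taking $p^*$ gives $\im\tau_\omega=\rho N$.
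Moreover $-\tau_\omega$ is the ratio of the Hankel determinants of orders $r+1$ and $r$ of the measure $\varpi_k\omega$. Hence, by
\cite[Lemma~7.2 and Thm.~7.3(a)]{ADN}, $\tau_\omega$ is the Belinski--Zakharov soliton on $\R^4$ with the data $(\omega,r)$, with the two Killing fields exchanged.

\begin{proposition}\label{prop:soliton}
The function $\tau_\omega$ is a contractive solution, and $\alpha_+(\kappa,k)=p(\kappa)/p^*(\kappa)$. With the probability measure $\mu_k=|p|^2\omega_k/N$,
\begin{equation}\label{eq:clark}
\frac1{1-\lambda\alpha_+\alpha_-}(\kappa,k)=\int\frac{d\mu_k(x)}{1-\lambda_k(\kappa)/\lambda_k(x)} .
\end{equation}
\end{proposition}
\begin{proof}
Under integrals and in identities of polynomials, $\lambda$ means $\lambda_k(x)=\varpi/\bar\varpi$. We have $4i\rho\,\partial\varpi=(1-\lambda^{-1})\varpi$ and
$4i\rho\,\db\varpi=(1-\lambda)\varpi$. Derivatives of $p$ lie in $\cP_{r-1}$, so they do not contribute to $d\tau_\omega$. Therefore
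\[
a_+=\frac1N\int p^2\,d\omega_k,\qquad \bar a_-=\frac1N\int\lambda p^2\,d\omega_k,
\]
and $|a_\pm|\le1$. For $g\in\cP_r$, apply \eqref{eq:orth} to the difference quotients of $g$ at $k$ and at $\bar k$. This gives
\[
\int pg\,d\omega_k=g(k)\int p\,d\omega_k,\qquad\int\lambda pg\,d\omega_k=g(\bar k)\int\lambda p\,d\omega_k .
\]
Taking $g=p^*$ and $g=p$, we see that $p^*(k)\ne0$ and
\begin{equation}\label{eq:values}
\int p\,d\omega_k=\frac N{p^*(k)},\qquad a_+=\frac{p(k)}{p^*(k)},\qquad\int\lambda p\,d\omega_k=\bar a_-\int p^*\,d\omega_k .
\end{equation}

We claim that
\begin{equation}\label{eq:dp}
4i\rho\,\partial p=\lambda^{-1}(p-a_+p^*)+(a_+-1)p,\qquad 4i\rho\,\db p=\bar a_-(p^*-p).
\end{equation}
By \eqref{eq:values} the right sides lie in $\cP_{r-1}$. The equations \eqref{eq:dp} are equivalent to
\begin{equation}\label{eq:dwp}
\begin{aligned}
4i\rho\,\partial(\varpi p)&=a_+(\varpi p-\bar\varpi p^*),\\
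4i\rho\,\db(\varpi p)&=(1-\bar a_-)\varpi p-\lambda(\varpi p-\bar a_-\bar\varpi p^*).
\end{aligned}
\end{equation}
The right sides of \eqref{eq:dwp} annihilate $\cP_{r-1}$. For the first this is \eqref{eq:orth} and its conjugate. For the second, note that $\lambda g$ is an
element of $\cP_{r-1}$ plus a multiple of $1/(x-\bar k)$, and that
\begin{equation}\label{eq:extra}
\int\frac{\varpi p-\bar a_-\bar\varpi p^*}{x-\bar k}\,d\omega=0
\end{equation}
by the last identity of \eqref{eq:values}. The derivatives of $p$ are determined by the derivative of \eqref{eq:orth}, so the claim follows.

By \eqref{eq:dp}, its conjugate and \eqref{eq:conn}, the quotient $p/p^*$ satisfies \eqref{eq:riccati} with the upper sign. At $\kappa=k$ the second equation of
\eqref{eq:riccati} is \eqref{eq:dirac}. So $\tau_\omega$ is a contractive solution, and $\alpha_+=p/p^*$ by the uniqueness in Proposition~\ref{prop:data}.

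Next let $C(\kappa)=\int\varpi p\,(x-\kappa)^{-1}d\omega$ and $C^*(\kappa)=\int\bar\varpi p^*(x-\kappa)^{-1}d\omega$. The difference quotient of $\lambda$ between $x$ and $\kappa$ is a
multiple of $1/(x-\bar k)$. So \eqref{eq:dwp} and \eqref{eq:extra} give
\[
4i\rho\,\partial C=a_+(C-C^*),\qquad 4i\rho\,\db C=(1-\bar a_-)C-\lambda_k(\kappa)(C-\bar a_-C^*).
\]
It follows that $C^*/C$ satisfies \eqref{eq:riccati} with the lower sign. As $C(k)\ne0$ by \eqref{eq:values}, we get $\alpha_-=C^*/C$. Finally, by \eqref{eq:orth},
\[
p^*C=N\int\frac{x-k}{x-\kappa}\,d\mu_k,\qquad pC^*=N\int\frac{x-\bar k}{x-\kappa}\,d\mu_k .
\]
Since $(x-k)-\lambda_k(\kappa)(x-\bar k)=(1-\lambda_k(\kappa))(x-\kappa)$, we have $p^*C-\lambda pC^*=(1-\lambda)N$, and \eqref{eq:clark} follows.
\end{proof}

For any pair of Schur functions put $\Theta=\lambda_i\alpha_+\alpha_-$. By the Herglotz theorem, \eqref{eq:clark} with $k=i$ defines a probability measure $\mu$ on
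$\R\cup\{\infty\}$, the Clark measure of $\Theta$ \cite{Clark}. If $\Theta$ is meromorphic inner, then on $\R$ the measure $\mu$ is supported on the solutions $w$ of
\eqref{eq:nodes}. They are simple, and
\begin{equation}\label{eq:mass}
\mu(\{w\})=\frac2{(1+w^2)|\Theta'(w)|}.
\end{equation}

\begin{proposition}\label{prop:finite}
Every pair of finite Blaschke products with $\Theta(\infty)\ne1$ is the spectral data of a normalised solution of the form $\tau_\omega$, up to an isometry of the target.
\end{proposition}
\begin{proof}
Write $\alpha_+=e^{i\vartheta}p/p^*$, with $p$ monic of degree $r$ and with zeros in $\Hb$. Put $\omega=|x-i|\,|p|^{-2}\mu$. It has $\deg\Theta>r$ atoms. For
$g\in\cP_{r-1}$ consider
\[
\frac{g(\kappa)}{(\kappa+i)\,p^*(\kappa)\,(1-\Theta(\kappa))}=\frac{g(\kappa)}{2i\,p^*(\kappa)}\int\frac{x-i}{x-\kappa}\,d\mu(x).
\]
This function is $O(\kappa^{-2})$ at infinity. It has poles only at the atoms, because the zeros of $(\kappa+i)p^*$ are poles of $\Theta$ of at least the same
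order. The sum of its residues vanishes, so $\int(x-i)g/p^*\,d\mu=0$. This is \eqref{eq:orth} at $k=i$. Hence $p_i=p$, $N(i)=1$ and $\mu_i=\mu$. By
Proposition~\ref{prop:soliton}, $\tau_\omega$ has the data $(e^{-i\vartheta}\alpha_+,e^{i\vartheta}\alpha_-)$. The normalised solution $\tau$ given by
\begin{equation}\label{eq:rot}
\frac{\tau-i}{\tau+i}=e^{i\vartheta}\,\frac{\tau_\omega-\tau_\omega(i)}{\tau_\omega-\overline{\tau_\omega(i)}}
\end{equation}
therefore has the data $(\alpha_+,\alpha_-)$.
\end{proof}

\subsection{The formula}\label{subsec:formula}
For $k\in\Hb$ define continuous functions of $\xi$ on the unit circle by
\[
\sigma_k=1+\tfrac12(1+ik)(\bar\xi-1),\qquad F_k=\frac{\sigma_k}{|\sigma_k|},\qquad h_k=\frac{F_k-1}{\bar\xi-1}.
\]
If $\xi=\lambda_i(x)$, then $\sigma_k=(x-k)/(x-i)$, $F_k=\varpi_k/\varpi_i$ and $2ih_k=(x-i)(F_k-1)$. With $c=\lambda_i(k)$ we have $(1-c)\sigma_k=1-c\bar\xi$. So
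\begin{equation}\label{eq:accretive}
\re\bigl((1-c)F_k(\xi)\bigr)>0\qquad\text{if }k\in\overline\Hb\text{ and }\xi\ne c .
\end{equation}

Let $U$ be a unitary operator on a Hilbert space, $E$ a closed subspace with orthogonal projection $\Pi$, and $\varphi,\varphi^*\in E$ unit vectors. Inner
products are linear in the first variable. By \eqref{eq:accretive} the compression $\Pi F_k(U)|_E$ is invertible for $k\in\Hb$, and the norm of its inverse
is bounded in terms of $k$ alone. The \emph{closed formula} is
\begin{equation}\label{eq:closed}
\begin{gathered}
G=\frac{\bigl|(l_1-l_2)\,d\theta^1+i(l_1+l_2)\,d\theta^2\bigr|^2}{\langle|\sigma_k(U)|^{-1}f,f\rangle},\qquad f=\bigl(\Pi F_k(U)|_E\bigr)^{-1}\varphi,\\
l_1=\langle(h_k(U)-1)f,\varphi\rangle,\qquad l_2=\langle h_k(U)f,\varphi^*\rangle .
\end{gathered}
\end{equation}
It is unchanged if $f$ is replaced by a non-zero multiple.

\begin{lemma}\label{lem:finiteformula}
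The solution \eqref{eq:rot} is given by \eqref{eq:closed} on the space $L^2(\omega_i)$, where $U$ is multiplication by $\lambda_i(x)$, $E=\cP_r$,
$\varphi=e^{i\vartheta/2}p_i$ and $\varphi^*=e^{-i\vartheta/2}p_i^*$. The right side of \eqref{eq:closed} is even in $\rho$ wherever it is defined.
\end{lemma}
\begin{proof}
By \eqref{eq:orth}, the orthogonal complement of $\varphi$ in $E$ is $(x+i)\cP_{r-1}$. Also $\langle F_kf,(x+i)g\rangle=\int\varpi_kf\bar g\,d\omega$. So $f$ is a multiple of $p_k$,
and we may take $f=p_k$. Then
\begin{align*}
2il_2&=\int(\varpi_k-\varpi_i)\,p_k\varphi\,d\omega=-e^{i\vartheta/2}\bigl(\tau_\omega(k)-\tau_\omega(i)\bigr),\\
2il_1&=\int(\varpi_k-\bar\varpi_i)\,p_k\varphi^*\,d\omega=-e^{-i\vartheta/2}\bigl(\tau_\omega(k)-\overline{\tau_\omega(i)}\bigr).
\end{align*}
Hence $\tau=i(l_1+l_2)/(l_1-l_2)$. The denominator of \eqref{eq:closed} is $N$, and $|l_1|^2-|l_2|^2=\rho N$ since $\im\tau_\omega(i)=1$. So \eqref{eq:closed} is
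\eqref{eq:G}. The computation is also valid for $\rho<0$. It shows that, in a fixed real basis, \eqref{eq:closed} equals $|d\theta^1+\tau_\omega d\theta^2|^2/N$. Under
$\rho\mapsto-\rho$, $\tau_\omega$ is conjugated and $N$ is unchanged.
\end{proof}

For a general pair we take for $U$ a two-sided CMV matrix \cite{CMV}, \cite[\S4.2]{Simon}. Regard $\alpha_\pm$ as functions of $\xi=\lambda_i(\kappa)$ in the unit
disc. Define $\gamma_j$, $j\in\Z$, by requiring that
\[
\alpha_-\text{ has the Schur parameters }\gamma_0,\gamma_1,\dots,\qquad\alpha_+\text{ has the Schur parameters }-\bar\gamma_{-1},-\bar\gamma_{-2},\dots
\]
A sequence that terminates with a parameter of modulus one is continued by zeros. On $\ell^2(\Z)$, with the standard basis $\delta_j$, let
\[
\Gamma_j=\begin{pmatrix}\bar\gamma_j&\sqrt{1-|\gamma_j|^2}\\ \sqrt{1-|\gamma_j|^2}&-\gamma_j\end{pmatrix}
\]
act on the span of $\delta_j,\delta_{j+1}$. Put $\mathcal L=\bigoplus\Gamma_{2j}$, $\mathcal M=\bigoplus\Gamma_{2j-1}$, and
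\begin{equation}\label{eq:cmv}
U=\mathcal L\mathcal M,\qquad E=\ell^2(\Z_{\le0}),\qquad\varphi^*=\delta_0,\qquad\varphi=\mathcal M^*\delta_0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
The map $\tau\mapsto(\alpha_+,\alpha_-)$ is a continuous injection of a compact space, by Lemma~\ref{lem:inj}. Its image contains the pairs of
Proposition~\ref{prop:finite}. These are dense, since every Schur function is a limit of finite Blaschke products and $\alpha_-$ may be multiplied by a
unimodular constant close to $1$. So the map is a homeomorphism onto all pairs, and the solitons are dense.

It remains to show that its inverse is \eqref{eq:closed} with the data \eqref{eq:cmv}. Consider first a sequence with $\gamma_{-1-r}=-1$ for an even $r$,
$|\gamma_m|=1$ for some $m\ge0$, and $|\gamma_j|<1$ in between. Then $U$ and $\Pi$ preserve the span of $\delta_{-r},\dots,\delta_m$. On this span $U$ is the CMV matrix
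of the measure $\tilde\mu$ on the circle with the Verblunsky coefficients $\gamma_{-r},\dots,\gamma_m$. Assume that $\xi=1$ is not an atom of $\tilde\mu$.

Let $\phi_r$ be the $r$-th orthonormal polynomial of $\tilde\mu$ and $\phi_r^*$ its reversed polynomial. We use three standard facts.
\begin{itemize}[leftmargin=*]
\item In $L^2(\tilde\mu)$, $U$ is multiplication by $\xi$, $E$ is spanned by $\xi^{-r/2},\dots,\xi^{r/2}$, $\varphi=\xi^{-r/2}\phi_r$ and $\varphi^*=\xi^{-r/2}\phi_r^*$
\cite[\S4.2]{Simon}.
\item By the Szeg\H o recursion, $\phi_r/\phi_r^*$ has the Schur parameters $-\bar\gamma_{-1},\dots,-\bar\gamma_{-r},1$. So it equals $\alpha_+$.
\item By Khrushchev's formula \cite{Kh}, \cite[\S9.2]{Simon}, the Schur function of $|\phi_r|^2\tilde\mu$ is $\phi_r/\phi_r^*$ times the function with the parameters
$\gamma_0,\dots,\gamma_m$. So $|\phi_r|^2\tilde\mu$ is the Clark measure $\mu$.
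\end{itemize}
Consequently $\tilde\mu$ is a constant multiple of $|x+i|^{2r}\omega_i$, with $\omega$ as in Proposition~\ref{prop:finite}. Up to a constant, the unitary map
$g\mapsto\xi^{-r/2}(x+i)^{-r}g$ identifies the data of Lemma~\ref{lem:finiteformula} with \eqref{eq:cmv}. So the formula holds for these sequences.

Such sequences are dense among all sequences in the closed disc, for the product topology. The pair $(\alpha_+,\alpha_-)$ depends continuously on the
sequence. So do $U$, $U^*$ and $\varphi$ in the strong topology, hence also $F_k(U)$, $h_k(U)$ and $|\sigma_k(U)|^{-1}$. The inverses in \eqref{eq:closed} are
uniformly bounded, so $f$ is continuous as well. Thus the formula holds for every pair.
\end{proof}

\section{The axis}\label{sec:axis}
This section shows that a contractive solution is regular exactly when its spectral data are meromorphic inner, and that it is then complete.

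\begin{proposition}\label{prop:direct}
The spectral data of a regular contractive solution are meromorphic inner.
\end{proposition}
\begin{proof}
Put $J=G^{-1}dG$. From \eqref{eq:forms}, $\rho J$ is locally bounded on $\overline\Hb$; at a turning point this holds because
$|J|\le C(|ds|/s+|dt|/t)$. On a rod, in the basis of \eqref{eq:forms}, $\rho J_z\to0$ and
\[
\rho J_\rho\to2\begin{pmatrix}1&BC\\0&0\end{pmatrix}\qquad(\rho\to0).
\]
Fix $x\in\R$ and $\delta>0$ such that $[x-\delta,x+\delta]$ contains no turning point except possibly $x$. Let $|\kappa-x|<\delta/2$ and $\im\kappa>0$. Let $T(\kappa)$ be
the transport of \eqref{eq:lax} around the boundary of $\{|k-x|\le\delta,\ \rho\ge\varepsilon\}$, counter-clockwise from $k_1=x+i\delta$. Here $\varepsilon<\im\kappa$, and $\eta$
is the branch that tends to $1$ on the lower side. The transport does not depend on $\varepsilon$. Since $1-\eta=O(\rho)$, we may let $\varepsilon\to0$ by dominated convergence.

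On the two arcs the transport is holomorphic and invertible for all $|\kappa-x|<\delta/2$. For real $\kappa$ we have $|\eta|=1$ there, so it is real with
positive determinant. On a rod the system becomes
\[
\frac{d\Psi^2}{dz}=0,\qquad\frac d{dz}\bigl((\kappa-z)\Psi^1\bigr)=BC\,\Psi^2 .
\]
So the transport from $z_1$ to $z_2$ is a real rational matrix in $\kappa$, with determinant $(\kappa-z_1)/(\kappa-z_2)$. Altogether $T$ extends meromorphically to the
disc $|\kappa-x|<\delta/2$ and is real on its diameter. Its determinant is holomorphic, non-zero, and negative on the diameter.

Let $\mathcal J$ be the real rotation by $\pi/2$ for $G(k_1)$; it acts by $\zeta\mapsto-\zeta$. The loop lifts to a path joining the two sheets of the double cover.
So $\mathcal JT$ represents the symmetry of \eqref{eq:zeta} that combines the deck transformation with $\zeta\mapsto-\zeta$. If solutions are labelled by their
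values at the branch point, this symmetry is $\zeta\mapsto-\zeta$. Hence $\mathcal JT$ is trace-free, and the line of the solution that defines $\alpha_+$ is one of its
eigenlines. The eigenvalues $\pm(-\det T)^{1/2}$ are holomorphic on the disc and real on the diameter. So this eigenline extends holomorphically to the
disc and is real for real $\kappa$.

Transport along a fixed path from $k_1$ to $i$ preserves these properties for $\kappa$ near $x$. For real $\kappa$ and real $\Psi$ we have $|\eta\zeta|=1$. So $\alpha_+$
extends across $x$ with modulus one on $\R$, and by reflection it is meromorphic on $\C$. The same argument for $-\bar\tau$ applies to $\alpha_-$.
\end{proof}

\begin{proposition}\label{prop:converse}
If the spectral data of a contractive solution are meromorphic inner, then it is regular, and its turning points are the real solutions of \eqref{eq:nodes}.
\end{proposition}
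\begin{proof}
A meromorphic inner function is the product of $e^{ib\kappa}$, $b\ge0$, and a Blaschke product whose zeros have no finite accumulation point. So it is
a limit of finite Blaschke products, uniformly on a complex neighbourhood of each compact subset of $\overline\Hb$. Choose such approximations of $\alpha_\pm$, with
$\Theta(\infty)\ne1$. The corresponding solitons $G_j$ converge to $G$ on $\Hb$ by Theorem~\ref{thm:spec}. We estimate them through
Lemma~\ref{lem:finiteformula}. All constants below are independent of $j$. Fix $x_0\in\R$.

\emph{Rods.} Let $\Theta(x_0)\ne1$. Then the atoms of the approximations stay outside a fixed neighbourhood of $x_0$. On these atoms $F_k$, $h_k$, $|\sigma_k|^{-1}$ and
their conjugates extend holomorphically in $(\rho,z)$ to a fixed polydisc about $(0,x_0)$, with uniform bounds. By \eqref{eq:accretive} the compression of $F_k$
is uniformly invertible on a smaller polydisc. At the centre the denominator of \eqref{eq:closed} is bounded below, since $\|f\|\ge1$. So the $G_j$ are
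holomorphic and uniformly bounded on a fixed polydisc.

They are even in $\rho$. For $\rho=0$ the values of $F_k$ and $h_k$ on the atoms do not depend on $z$, and $|l_1|=|l_2|$. So $G_j$ has a constant null vector on
the axis. By Montel's theorem, $G$ is real-analytic in $(\rho^2,z)$ near $x_0$ and has a constant null vector on the axis. By \ref{A2} it has the first form
of \eqref{eq:forms}.

\emph{Turning points.} Let $\Theta(x_0)=1$. By Hurwitz's theorem a fixed neighbourhood of $x_0$ contains exactly one atom $w=w_j$, and $w_j\to x_0$. Let
$e\in L^2(\omega_i)$ be the unit vector supported at $w$. By \eqref{eq:mass}, $|\langle\varphi,e\rangle|^2=\mu(\{w\})$ is bounded below. Write
\[
w-k=\sq^2,\qquad\sq=\varrho_1-i\varrho_2,\qquad\text{so that}\qquad\varpi_k(w)=\sq/\bar\sq,\qquad(s,t)=(\varrho_1^2,\varrho_2^2).
\]
Let $\hat F_k$ be $F_k$ with its value at $w$ replaced by $-i/\varpi_i(w)$, and let $T_k=\Pi\hat F_k|_E$. At $k=w$ the new value of $(1-c)\hat F_k$ is $2/|w-i|>0$. So, as above,
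$T_k$ is holomorphic in $(\rho,z)$ and uniformly invertible near $k=w$. Put $\epsilon=(\varpi_k(w)+i)/\varpi_i(w)$ and
\[
f=\bigl(1+\epsilon\langle T_k^{-1}\Pi e,e\rangle\bigr)T_k^{-1}\varphi-\epsilon\langle T_k^{-1}\varphi,e\rangle\,T_k^{-1}\Pi e .
\]
Then $\langle f,e\rangle=\langle T_k^{-1}\varphi,e\rangle$, and $\Pi F_kf$ is a multiple of $\varphi$.

We show that $|\langle T_w^{-1}\varphi,e\rangle|$ is bounded below. Write $T_w^{-1}\varphi=f'+\beta\varphi$ with $f'\in E$ and $f'(w)=0$. The polynomial $v=(x+i)f'/(x-w)$ lies in
$(x+i)\cP_{r-1}$, so it is orthogonal to $\varphi$. The norm of its restriction to the atoms other than $w$ is at most $C\|f'\|$. Orthogonality to $\varphi$ bounds
$\langle v,e\rangle$ by a multiple of this norm. So $\|v\|\le C\|f'\|$. From $\langle\hat F_w(f'+\beta\varphi),v\rangle=0$ we get
\[
C^{-1}\|f'\|^2\le\int_{x\ne w}\frac{|x-i|}{|x-w|}\,|f'|^2\,d\omega_i=\langle\hat F_wf',v\rangle\le|\beta|\,\|v\|\le C|\beta|\,\|f'\| .
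\]
Hence $1\le\|T_w^{-1}\varphi\|\le C|\beta|$. As $\langle T_w^{-1}\varphi,e\rangle=\beta\langle\varphi,e\rangle$, the lower bound follows.

In particular $f\ne0$ near $k=w$, and we may use it in \eqref{eq:closed}. Multiply the numerator and the denominator by $|\sq|^2$. The quantities $\bar\sq f$,
$\bar\sq l_1$ and $\bar\sq l_2$ are holomorphic in $(\varrho_1,\varrho_2)$, uniformly bounded, and zero at the origin. The new denominator is
\[
\int_{x\ne w}|\sigma_k|^{-1}\,|\bar\sq f|^2\,d\omega_i+|w-i|\,|\langle T_k^{-1}\varphi,e\rangle|^2 .
\]
It is holomorphic in $(\varrho_1,\varrho_2)$, uniformly bounded, and bounded below at the origin. So the $G_j$ are holomorphic and uniformly bounded on a fixed
polydisc, and they vanish at the origin. They are even in each $\varrho_l$, because they are even in $\rho$.

In the limit, $G$ is real-analytic in $(s,t)$ near $x_0$, with $G(0)=0$ and $\det G=4st$. Its linear part $sM_1+tM_2$ has the determinant $4st$. So the null
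vectors of the two adjacent rods, which annihilate $M_1$ and $M_2$ respectively, are linearly independent. By \ref{A2}, $G$ has the second form of \eqref{eq:forms}.
\end{proof}

\begin{lemma}\label{lem:complete}
If a regular contractive solution has a turning point $w$, then $e^{2\nu}\ge C^{-1}/|k-w|$ for large $|k|$. In particular its metric is complete.
\end{lemma}
\begin{proof}
A hyperbolic geodesic issuing from $w$ has the velocity $-i\rho\lambda$, where $\lambda=\lambda_k(w)$ has modulus one. Along it, by \eqref{eq:nu},
\[
\frac d{d\ell}\Bigl(\nu+\frac12\log|k-w|\Bigr)=\frac14\re\bigl((1-q)\lambda\bigr)+\frac14\re(1-\lambda)=\frac14\bigl(1-\re(q\lambda)\bigr)\ge0 .
\]
The function $\nu$ extends continuously to the rods \cite[\S2.2]{ADN}, so it is bounded on a small half-circle about $w$. Every point outside the half-circle
lies on a geodesic from $w$ that has crossed it. This proves the bound, and paths with $k\to\infty$ have infinite length.
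\end{proof}

\section{Proof of the main theorem}\label{sec:proofs}
This section states Theorem~\ref{thm:main} in detail and deduces it from the preceding results.

\begin{theorem}[Theorem~\ref{thm:main}, detailed form]\label{thm:full}
Let $(M,g)$ be a complete toric Ricci-flat manifold whose action has a fixed point.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item The group $\pi_1(M)$ is trivial or infinite cyclic, and the universal cover $\tilde M$ has global Weyl coordinates. Fix these, and a basis of the Lie
algebra of the torus in which $G(i)$ is the identity. Then there is a unique pair of Schur functions for which $G$ is given by \eqref{eq:closed} and
\eqref{eq:cmv}. Both functions are meromorphic inner, and the turning points are the real solutions of \eqref{eq:nodes}. The matrix $G$ is a locally uniform
limit of solitons on $\R^4$.
\item The action on $\tilde M$ has finitely many fixed points if and only if $\alpha_\pm$ are rational. In that case $g$ is the soliton of \cite[Thm.~7.3]{ADN} with
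data $(\omega,r,\gamma)$, where $\gamma>0$ exactly when $\Theta(\infty)=1$. Here $r=\deg\alpha_+$, and $(\omega,\gamma)$ is determined by $G$ up to a common positive factor.
\item Conversely, let $\alpha_\pm$ be meromorphic inner functions for which \eqref{eq:nodes} has a real solution. Then \eqref{eq:closed}, \eqref{eq:cmv} and \eqref{eq:nu}
define a complete toric Ricci-flat metric with conical singularities along the axis. It is smooth for some lattice if and only if it satisfies the
lattice condition \ref{A3}.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) By Proposition~\ref{prop:weyl}, $\tau$ is a regular contractive solution on $\Hb$, and it is normalised by the choice of basis. Theorem~\ref{thm:spec} gives the
unique pair, the formula and the approximation by solitons. The remaining assertions are Propositions~\ref{prop:direct} and~\ref{prop:converse}.

(b) If $\alpha_\pm$ are rational, \eqref{eq:nodes} has finitely many solutions. Conversely, if it has finitely many, then the Clark measure is finitely supported. So $\Theta$
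is a finite Blaschke product, and so are its factors $\alpha_\pm$. If $\Theta(\infty)\ne1$, then Proposition~\ref{prop:finite} identifies the solution with $\tau_\omega$, and $\gamma=0$.

Let $\Theta(\infty)=1$, and write $\alpha_+=e^{i\vartheta}p/p^*$. Put $\tilde\mu=|x+i|^{2r}|p|^{-2}\mu$ and $\gamma=\tilde\mu(\{\infty\})>0$, and let $\omega=|x+i|^{1-2r}\tilde\mu$ on $\R$. By
Proposition~\ref{prop:soliton}, the spectral data of a soliton are determined, up to rotation, by the $r$-th orthogonal polynomial on the circle of the
measure $|x+i|^{2r}\omega_i$ and by this measure itself. They depend continuously on the measure as long as it has more than $r$ atoms.

Two families of solitons have measures that tend to $\tilde\mu$. The first has the data $(\alpha_+,e^{i\varepsilon}\alpha_-)$, $\varepsilon\to0$, and the second is $\tau_{\omega^\Omega}$ with
$\omega^\Omega=\omega+\gamma\Omega^{1-2r}\delta_\Omega$, $\Omega\to\infty$. By Theorem~\ref{thm:spec} they have the same limit up to isometries of the target. The first limit is $\tau$. By the
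proof of \cite[Lemma~7.2(ii)]{ADN}, $\tau_{\omega^\Omega}+\gamma\Omega$ converges to the solution with the family data $(\omega,r,\gamma)$. This identifies $\tau$.

For any family data, the same limit and Proposition~\ref{prop:soliton} show that $r$, $p$ and $\mu$ are determined by the spectral data. They determine $(\omega,\gamma)$
up to a common factor.

(c) Theorem~\ref{thm:spec} gives a contractive solution with these data. It is regular by Proposition~\ref{prop:converse} and complete by Lemma~\ref{lem:complete}. The
last statement is \ref{A3}.
\end{proof}

\section{Examples}\label{sec:examples}
We conclude with three classes of solutions, which play no part in the proofs.

\emph{Gibbons--Hawking metrics.} Let $\alpha_+=1$. Then $\gamma_{-1}=-1$, and in \eqref{eq:closed} we may take $f=\varphi=\varphi^*$. This gives
\[
\tau=i-\int|x-i|\,(\varpi_k-\varpi_i)\,d\mu,\qquad\frac{\im\tau}\rho=\int\frac{|x-i|}{|x-k|}\,d\mu(x).
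\]
So the metric is the Gibbons--Hawking metric with the potential $\im\tau/\rho$. Discrete measures with infinitely many atoms give the toric metrics of \cite{AKL}. If
$|a_\pm|=1$ at a single point, then $\alpha_\pm(\cdot,k)$ is constant there by the maximum principle. Hence every complete toric Ricci-flat metric with a fixed point
that is not of Gibbons--Hawking type has $\cN_+<0$ and $\cN_-<0$ on all of $\cB^\circ$. This is the equality case of the Schwarz lemma.

\emph{The Kasner metric.} The pair $\alpha_\pm=0$ corresponds to $\tau=i$, that is, to the Kasner metric with the exponents $(\frac23,\frac23,-\frac13)$. It is contractive
but not regular. By Theorem~\ref{thm:spec} it is nevertheless a limit of solitons, for instance of those with $\alpha_+=\lambda_i^r$ and $\alpha_-=-\lambda_i^r$ as $r\to\infty$.

\emph{Periodic metrics.} The toric instantons with Kasner ends of \cite{KRWY}, and the periodic limits of \cite{Oz}, have infinite cyclic fundamental group. By
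Theorem~\ref{thm:full} their universal covers are solitons with infinitely many poles. They are given by \eqref{eq:closed} for a pair of meromorphic inner functions
for which the solutions of \eqref{eq:nodes} form a periodic set.

\end{document}
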